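\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,url}

\title{faithful tropicalization of quasi-projective varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\GG}{\mathbb{G}}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\trop}{trop}
\DeclareMathOperator{\Trop}{Trop}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\inn}{in}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{introall}{Theorem \ref{thm:all}}
\newtheorem*{introsmooth}{Theorem \ref{thm:smooth}}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
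\newtheorem{cor}[thm]{Corollary}

\begin{document}

\begin{abstract}
Every quasi-projective variety over an algebraically closed, nontrivially valued non-Archimedean field has a closed embedding in a toric variety whose tropicalization map admits a continuous section. For a smooth variety, the image of the section can be made a strong deformation retract of the Berkovich space that contains any prescribed compact skeleton. We assume no semistable model and place no restriction on the characteristic.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the existence of faithful tropicalizations. A closed embedding of a variety $X$ in a toric variety gives a proper surjection $\trop\colon X^{\an}\to\Trop(X)$, and the Berkovich space $X^{\an}$ is the inverse limit of these polyhedral images \cite{P09, FGP14}. As in \cite{CHW14, K16}, we call the tropicalization \textbf{faithful} if $\trop$ has a continuous section. In that case $\Trop(X)$ is a retract of $X^{\an}$.

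Faithful tropicalizations are known for special families. These include Grassmannians of planes \cite{CHW14}, linear spaces and some varieties built from them by torus actions \cite{DP16}, and hypertoric varieties \cite{K16}. Gubler, Rabinoff, and Werner gave a sufficient criterion in terms of tropical multiplicities \cite{GRW17}. For Mumford curves, Jell showed that any embedding can be refined to a faithful one with all multiplicities one \cite{J20}. For a general variety, as Kutler points out in \cite{K16}, no method of producing a faithful tropicalization was known.

Much more is known about the related problem of mapping a given skeleton injectively \emph{into} a tropicalization. This was solved for curves in \cite{BPR16} and for strictly semistable pairs in \cite{GRW16}, with refinements in \cite{KY16, APW26}. It is solved without models in \cite{D12, DHLY24}. However, the functions which separate the points of a skeleton have zeros and poles. These create new cells of $\Trop(X)$, over which a section need not exist. In another direction, Hrushovski and Loeser proved that $X^{\an}$ deformation retracts onto a polyhedral subset \cite{HL16}, but their retraction does not come from an embedding.

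We solve the existence problem in all dimensions and characteristics.

\begin{introall}
Every quasi-projective variety over $K$ has a faithful tropicalization.
\end{introall}

On its own, this allows a tropicalization that sees very little of $X^{\an}$. Our main result says that a smooth variety has faithful tropicalizations which recover its homotopy type, together with any prescribed finite amount of piecewise linear data. The terms in the statement are defined in Section \ref{sec:charts}.

\begin{introsmooth}
Let $X$ be a smooth quasi-projective variety over $K$. Fix a morphism $X\to T_0$ to a torus, piecewise linear functions $\varphi_1,\dots,\varphi_m$ on $X^{\an}$, and a compact subset $\Sigma_0$ of a tropical skeleton. There are a smooth toric variety $Y$, a closed embedding $X\to Y\times T_0$ over $T_0$, and a continuous section $s\colon\Trop(X)\to X^{\an}$ of the tropicalization map such that:
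\begin{itemize}
\item $s\circ\trop$ is the end of a strong deformation retraction of $X^{\an}$ onto the image of $s$;
\item the image of $s$ contains $\Sigma_0$;
\item each $\varphi_i$ is an integral piecewise linear function of the tropical coordinates.
\end{itemize}
\end{introsmooth}

In particular, $\trop$ is a homotopy equivalence. When $X$ is projective, the embedding can be taken in a projective space and the fibers of $\trop$ can be made arbitrarily small (Corollary \ref{cor:small}). For an arbitrary variety, any finitely many rational functions are among the coordinates of a faithful tropicalization of a dense open subset (Corollary \ref{cor:open}).

The proof avoids repairing an embedding one function at a time. We first turn the retraction of \cite{HL16} into a map $P\colon X^{\an}\to\RR^m$ whose components are differences of minima of valuations of sections of a line bundle. We then replace each such minimum by many general members of a linear system. The resulting tropicalization is $P(X^{\an})$ with cubes attached, and Bertini's theorem allows us to lift all the cubes compatibly (Theorem \ref{thm:realize}). General hyperplane sections were used in a related way by Luxton and Qu to construct sch\"on varieties \cite{LQ11}.

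Unlike the sections in \cite{K16, J20}, ours are usually not unique, and the tropical multiplicities are usually larger than one. We do not prove that every closed embedding of $X$ has a faithful refinement. Nor do we prove the deformation statement for singular $X$. The skeleta we use contain no closed points, whereas a retraction skeleton of a nodal cubic must contain the node \cite[Section 2]{DHLY24}.

Sections \ref{sec:charts} and \ref{sec:initial} collect what we need about skeleta and initial degenerations. In Section \ref{sec:retract} we construct $P$, and in Section \ref{sec:general} we construct the embedding and the section. The main results are deduced in Section \ref{sec:main}.

\medskip\noindent
\textbf{Notation.} The field $K$ is algebraically closed and complete for a nontrivial non-Archimedean valuation. Its valuation ring is $K^\circ$ and its value group is $\Gamma$, scaled so that $1\in\Gamma$. Varieties are integral. Affine functions have rational slopes and constant term in $\Gamma$, and polyhedra are cut out by such functions. A \textbf{cell} is the relative interior of a polyhedron, a \textbf{semilinear} set is a finite union of cells, and a semilinear function is one with semilinear graph. In $(\RR\cup\{\infty\})^n$ these terms apply stratum by stratum. The \textbf{faces} of a hyperplane arrangement are the cells on which its sign vector is constant.

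We use two polyhedral facts. First, a continuous semilinear function on $\RR^n$ is a minimum of maxima of affine functions. Second, a finite system of linear inequalities that can be satisfied up to arbitrarily small errors has a solution, and the distance from a point to the solution set is at most a constant times its error (Hoffman's bound).

\section{Charts and skeleta} \label{sec:charts}

Let $X$ be a quasi-projective variety of dimension $d\geq1$. Fix a closure $\ol X\subseteq\PP^l$, normal if $X$ is normal, on which no coordinate $y_j$ vanishes identically. A \textbf{form} is a homogeneous polynomial in the $y_j$. For a form $g$ and a finite set $V$ of forms, put
\[ v(g)=\val g-\deg(g)\min_j\val y_j,\qquad v(V)=\min_{g\in V}v(g). \]
The functions $v(g)\colon\ol X^{\an}\to\RR\cup\{\infty\}$ define the topology of $\ol X^{\an}$.

A function on $X^{\an}$ is \textbf{piecewise linear} (PL) if it equals $v(V)-v(V')$, where neither $V$ nor $V'$ has a common zero on $X$. For projective $X$ these are the usual model functions. The PL functions form a group which is closed under minima and contains $\Gamma$. They include $\val u$ for every unit $u$, as one sees by writing $u$ locally as a ratio of forms.

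Fix a finite set $V_\partial$ of forms over $K^\circ$, nonzero on $X$, whose common zero locus in $\ol X$ is $\ol X\setminus X$. Put
\[ \lambda=1+v(V_\partial). \]
This is a proper PL function $X^{\an}\to[1,\infty)$. By the Nullstellensatz, every PL function is $O(\lambda)$.

A \textbf{chart} is a list $x_0,\dots,x_n$ of forms over $K^\circ$ of a common degree $e$, nonzero on $X$. We require it to include all monomials of degree $e$ and all products $gy_j^{e-\deg g}$ with $g\in V_\partial$. A chart embeds $\ol X$ in $\PP^n$, and $X$ is a union of intersections of $\ol X$ with torus orbits. We write $T$ for the dense torus, $M$ for its character lattice, $N_\RR=\operatorname{Hom}(M,\RR)$, and $U=X\cap T$. The map $\trop\colon U^{\an}\to N_\RR$ is proper. We also write
\[ v=(v(x_0),\dots,v(x_n))\colon\ol X^{\an}\to[0,\infty]^{n+1}. \]
Since $v(x_i)=\val x_i-\min_j\val x_j$, this is the extended tropicalization map of the chart. A chart of degree $e'$ \textbf{refines} this one if it includes all $x_iy_j^{e'-e}$.

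A PL function is \textbf{monomial} in a chart if it equals $\val V-\val V'$, where $\val V=\min_{g\in V}\val g$. Here $V$ and $V'$ are sets of monomials $cx^\alpha$ of a common degree, neither having a common zero on $X$. Such a formula also defines a function on all of $N_\RR$, and on the tropicalization of each orbit that meets $X$. After refining the chart, any finitely many PL functions are monomial, and any finitely many nonzero rational functions are scalar multiples of characters. For a positive integer $C$, the \textbf{truncated coordinates}
\[ \xi_i=\min(v(x_i),C\lambda) \]
are monomial PL functions. Finally, a function is \textbf{definable} if it is a semilinear function of $v$ for some chart. It need not be continuous.

Let $z=(z_1,\dots,z_d)$ be nonzero rational functions. We denote by $\Sigma(z)$ the set of points of $X^{\an}$ at which
\[ \val\textstyle\sum_\alpha c_\alpha z^\alpha=\min_\alpha\big(\val c_\alpha+\langle\alpha,\val z\rangle\big) \]
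for all Laurent polynomials. This is the preimage of the Gauss skeleton of $\GG_m^d$, so it is closed in the locus where the $z_i$ are units. Its points are \textbf{generic}, meaning that they lie over the generic point of $X$, and $\val z$ has finite fibers on it.

For a finitely generated group $G$ of rational functions, the \textbf{tropical skeleton} $\Sigma(G)$ is the union of the $\Sigma(z)$ for $z\in G^d$; compare \cite{GRW17}. Its points are the images of the points of the corresponding set over any algebraically closed complete extension $K'$. If $K'$ has value group $\RR$, a point lies in the latter set exactly when the residues of the generators of $G$, rescaled to have valuation zero, have transcendence degree $d$. So it suffices to take $z$ from a finite generating set. The compact subsets of tropical skeleta include the skeleta of strictly semistable models and all finite sets of generic Abhyankar points.

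\begin{lem} \label{lem:rigid}
Let $z_1,\dots,z_d$ be units on a dense open subset $U_0\subseteq X$, and let $\Omega\subseteq\RR^d$ be an open cell. Let $s\colon\Omega\to U_0^{\an}$ be a continuous section of $\val z$.
\begin{enumerate}
\item The image of $s$ lies in $\Sigma(z)$.
\item A homotopy through such sections is constant.
\item In any chart in which the $z_i$ are scalar multiples of characters, the closure of $\trop(s(\Omega))$ is a finite union of $d$-dimensional polyhedra.
\end{enumerate}
\end{lem}

\begin{proof}
For a given Laurent polynomial, the equality defining $\Sigma(z)$ holds at $s(w)$ whenever the minimum is attained only once. Such $w$ are dense, so (1) follows by continuity. Part (2) follows because $\val z$ has finite fibers on $\Sigma(z)$. For (3), recall that $\Trop(U)$ has dimension $d$. After subdividing $\Omega$, the part of $\Trop(U)$ over each open cell is therefore a disjoint union of graphs of affine maps. A continuous section picks out one of these.
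\end{proof}

By \cite[Theorem 5.1]{D12} and the openness of finite flat maps, $\Sigma(z)$ is the closure of finitely many images of such sections, in the locus where the $z_i$ are units.

By a \textbf{skeleton} we mean a nonempty closed subset $\Upsilon\subseteq X^{\an}$ which, for some chart, lies in $U^{\an}$ and is mapped by $\trop$ injectively onto a finite union of $d$-dimensional polyhedra. This map is proper, hence a homeomorphism onto its image. By Lemma \ref{lem:rigid}, we have $\Upsilon\subseteq\Sigma(M)$, and the defining property persists when the chart is refined.

The function $\lambda$ is proper on $\trop(\Upsilon)$, so it has positive slope in every recession direction. Hence $v(x_i)<C\lambda$ on $\Upsilon$ for large $C$. We then say that the truncation is \textbf{inactive} on $\Upsilon$. In this case $\xi_i=v(x_i)$ on a neighborhood of $\trop(\Upsilon)$ in $N_\RR$. By Lemma \ref{lem:rigid}(2), a homotopy from the identity of $X^{\an}$ that preserves $\lambda$ and the $\xi_i$ fixes $\Upsilon$ pointwise.

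\section{Initial degenerations} \label{sec:initial}

Let $\gamma\subseteq N_\RR$ be a cell. The monomials $c\chi$ with valuation identically zero on $\gamma$ have residues which span the coordinate ring of a torus torsor $O_\gamma$ over the residue field. This gives a reduction map
\[ r_\gamma\colon\trop^{-1}(\gamma)\to O_\gamma. \]
We will repeatedly use the fact that \emph{the preimage of a Zariski closed set under $r_\gamma$ is open}.

For a closed subscheme $Z\subseteq T$, call $\gamma\subseteq\Trop(Z)$ a \textbf{Gr\"obner cell} if there is a closed subscheme $S_\gamma\subseteq O_\gamma$ whose preimage is the initial degeneration $\inn_wZ$ for every $w\in\gamma$. The set $\Trop(Z)$ is a finite disjoint union of Gr\"obner cells, and a cell contained in a Gr\"obner cell is again one \cite{G13, MS15}. We have $\dim S_\gamma\leq\dim Z-\dim\gamma$. For $Z=U$, the scheme $S_\gamma$ has pure dimension $d-\dim\gamma$, and $r_\gamma$ sends each point of $\Sigma(M)$ over $\gamma$ to a generic point of $S_\gamma$.

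The next lemma rests on the main theorem of \cite{DHLY24}, which we recall. There are finitely many rational functions $f_j$ whose valuations separate the points of $\Sigma(M)$, and such that the restriction to $\Sigma(M)$ of any $\val f$ is obtained from the $\val f_j$ and constants in $\Gamma$ by sums, differences, minima and maxima.

\begin{lem} \label{lem:reduced}
Every chart, with lattice $M$, has a refinement $U'\subseteq T'$ with the following property. If the residues of the rescaled characters in $M$ have transcendence degree $d$ on a component of some $\inn_wU'$, then this component is generically reduced. Every further refinement has the same property.
\end{lem}

\begin{proof}
The chart is defined over an algebraically closed complete subfield $K_0$ with countable nontrivial value group $\Gamma_0$. Choose the $f_j$ over $K_0$, and refine the chart over $K_0$ so that they are scalar multiples of characters. Let $M'$ be the new lattice.

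First let $\gamma$ be a $d$-dimensional cell of $\Trop(U')$ that projects injectively to $N_\RR$. Tropical multiplicities are invariant under field extension, so we may compute that of $\gamma$ over $K_0$. Choose $w\in\gamma$ whose coordinates have rational rank $d$ modulo $\Gamma_0$. Every point over $w$ lies in $\Sigma(M)$. So there is exactly one such point $x$, and its value group is generated by $\Gamma_0$ and $M'$. Choose $z\in(M')^d$ giving a basis of this group modulo $\Gamma_0$.

At $x$, the extension $K_0(X)/K_0(z)$ has trivial value group and residue field extensions. It has no defect by the generalized stability theorem \cite{Ku10}. Hence $z$ has local degree one at $x$. The tropical multiplicity of $\gamma$, multiplied by a lattice index, is the sum of the local degrees at the points over $w$ \cite[Section 7]{G16}. It is therefore one.

Now let $C$ be a component of $\inn_wU'$ as in the statement. Then $\Trop(C)$ contains a $d$-dimensional cone that projects injectively to $N_\RR$. For general $u$ in this cone and small $\epsilon>0$, we have $\inn_u(\inn_wU')=\inn_{w+\epsilon u}U'$. So the tropical multiplicity at $w+\epsilon u$ is at least the multiplicity of $C$, which must be one.

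It follows that the flat model with special fiber $\inn_wU'$ is smooth at the generic point of $C$. Its local ring there is a valuation ring of $K(X)$, with maximal ideal generated by that of $K^\circ$. In a further refinement, the local ring at a component as in the statement dominates one of these valuation rings. It therefore equals it, and that component is generically reduced too.
\end{proof}

Let $\gamma$ be a Gr\"obner cell of $U$. Let $u_e$, for $e$ in a finite set $E$, be Laurent polynomials that are nonzero on $U$ and all of whose terms have nonnegative valuation on $\gamma$. Each term has valuation either identically zero or strictly positive on $\gamma$. The terms of valuation zero define a subscheme $H_e\subseteq O_\gamma$, and for $x$ over $\gamma$ we have
\[ \val u_e(x)>0\iff r_\gamma(x)\in H_e. \]
Put $H_I=\bigcap_{e\in I}H_e$. Let $\Sigma'$ be the tropical skeleton of the group generated by $M$ and the $u_e$.

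\begin{lem} \label{lem:wall}
Suppose that $\dim(S_\gamma\cap H_I)\leq d-\dim\gamma-|I|$ for all $I\subseteq E$. Let $w\in\gamma$, and let $t\in[0,\infty)^E$ have support $I$.
\begin{enumerate}
\item If $x\in\Sigma'$ satisfies $\trop x=w$ and $\val u(x)=t$, then $r_\gamma(x)$ is a generic point of $S_\gamma\cap H_I$.
\item Let $\eta$ be a generic point of $S_\gamma\cap H_I$ at which both $S_\gamma$ and $S_\gamma\cap H_I$ are smooth. Then there is exactly one such $x$ with $r_\gamma(x)=\eta$.
\end{enumerate}
\end{lem}

\begin{proof}
The residue field is algebraically closed, so extending $K$ does not change the sets of irreducible components. We may thus assume $\Gamma=\RR$. Let $\cU$ be the flat model of $U$ with special fiber $\inn_wU$. Choose $\pi_e\in K$ of valuation $t_e$, and set
\[ \cU'=\cU[z_e^{\pm1}\mid e\in I]\big/(\pi_ez_e-u_e\mid e\in I). \]
Its special fiber is $(\inn_wU\cap H_I)\times\GG_m^I$, which has pure dimension $d$ if it is nonempty. By hypothesis, none of its generic points lies over $H_e$ for $e\notin I$. The points $x\in\Sigma'$ with the given valuations are therefore exactly the points that reduce to a generic point of this special fiber. This proves (1).

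In the situation of (2), the map $(u_e)_{e\in I}\colon\cU\to\AA^I$ is smooth over $\eta$. So $\cU'$ is smooth over $K^\circ$ at the unique generic point of its special fiber above $\eta$. The local ring there is a valuation ring, and exactly one point has this reduction.
\end{proof}

\section{Piecewise linear retractions} \label{sec:retract}

We use the theorem of Hrushovski and Loeser in the following form.

\begin{thm}[{\cite[Theorem 11.1.1 and Chapter 14]{HL16}}] \label{thm:HL}
Given a chart, there is a strong deformation retraction of $\ol X^{\an}$ onto a subset $\Upsilon_0$, with end map $\rho_0$, such that:
\begin{enumerate}
\item the homotopy preserves $v$, and it maps the analytification of every Zariski open set into itself;
\item if $f$ is definable, then so is $f\circ\rho_0$;
\item for some refinement of the chart, $v$ maps $\Upsilon_0$ injectively onto a semilinear set which has dimension $d$ at each of its points.
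\end{enumerate}
\end{thm}

Part (2) expresses the definability of the retraction over $K$, via quantifier elimination. Applying it to a definable injection of $\Upsilon_0$ into a power of $\RR\cup\{\infty\}$ gives the chart in (3). See also \cite[Section 2]{DHLY24}.

The set $\Upsilon_0\cap U^{\an}$ need not be closed in $X^{\an}$, so we cut it down. This is a simple variant of the tropical homotopy of \cite[Chapter 11]{HL16}.

\begin{lem} \label{lem:truncate}
Take a chart as in Theorem \ref{thm:HL}(3) in which the PL functions $\varphi_1,\dots,\varphi_m$ are monomial. There is a strong deformation retraction of $\Upsilon_0\cap U^{\an}$ onto a skeleton $\Upsilon$ which preserves $\lambda$ and the $\varphi_i$, and whose end map is semilinear. We can arrange that $\Upsilon$ contains any given compact subset of $\Upsilon_0\cap U^{\an}$.
\end{lem}

\begin{proof}
Identify $\Upsilon_0\cap U^{\an}$ with its image $Z\subseteq N_\RR$, a finite union of $d$-dimensional polyhedra. On $N_\RR$, the function $\lambda$ is Lipschitz and at least $1$. Choose an arrangement $\cH$ such that $Z$ is a union of faces and $\lambda,\varphi_i$ are affine on every face. Choose a complete rational simplicial fan on each of whose cones the linear part of every $\ell\in\cH$ has weakly constant sign. Write $w=\sum_ep_e(w)e$, where $e$ runs over generators of the rays and $p_e\geq0$ are the fan coordinates.

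There is a constant $C_0$ such that, if $p_e(w)\geq C_0$, then varying $p_e$ in $[C_0,\infty)$ keeps $w$ in the same face. Indeed, each $\ell\in\cH$ is either constant in the direction $e$ or has the sign of its slope in that direction.

Call $e$ \emph{neutral} if $\lambda$ is bounded on $\RR_{\geq0}e$. Suppose $w\in Z$, $e$ is neutral, and $p_e(w)\geq C_0$. Then $\lambda$ is bounded, hence constant, on $w+\RR_{\geq0}e$. So are the $\varphi_i$, since they are $O(\lambda)$. For an integer $C>C_0$, put
\[ \theta_C(w)=w-\sum_{e\text{ neutral}}\max\big(0,\,p_e(w)-C\lambda(w)\big)\,e. \]
The straight-line homotopy from the identity to $\theta_C$ preserves faces, $\lambda$, and the $\varphi_i$. It retracts $Z$ onto
\[ Z_C=\{w\in Z\mid p_e(w)\leq C\lambda(w)\text{ for all neutral }e\}. \]

Up to a bounded error, $\lambda$ is a linear combination with positive coefficients of the $p_e$ with $e$ not neutral. So $\lambda$ is proper on $Z_C$, and the corresponding set $\Upsilon$ is closed in $X^{\an}$. Each $w\in Z_C$ is the limit of $\theta_{C'}(w)$ as $C'$ increases to $C$, and $Z_C$ coincides with $Z$ near these points. Thus $Z_C$ has pure dimension $d$, and $\Upsilon$ is a skeleton. The last assertion holds for large $C$.
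\end{proof}

Smoothness enters through the inflation homotopy of \cite[Section 10.3]{HL16}. We give a proof of the version we need.

\begin{lem} \label{lem:inflate}
Suppose $X$ is smooth. Given finitely many PL functions, there is a homotopy preserving them from the identity of $X^{\an}$ to a map $p$ whose image consists of generic points. Moreover, $f\circ p$ is definable whenever $f$ is.
\end{lem}

\begin{proof}
Cover $X$ by finitely many affine sets $X_g=\{g\neq0\}\subseteq\ol X$, with $g$ a form over $K^\circ$, each having an \'etale map $z\colon X_g\to\AA^d$. For each $X_g$ we construct a homotopy which fixes the complement of $X_g^{\an}$ and makes every point of $X_g^{\an}$ generic. Composing these homotopies proves the lemma.

The ring $A=\cO(X_g)$ is generated by the functions $a_i=y^\beta/g$ with $|\beta|=\deg g$. Put $\mu=1+v(g)$. Then $\lambda=O(\mu)$, and $-\val f$ is at most a constant times $\mu$ for each $f\in A$.

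Let $\tau(f)=\sum_\alpha(\partial_\alpha f)T^\alpha$ be the Taylor homomorphism $A\to A[[T_1,\dots,T_d]]$, with $\tau(z_j)=z_j+T_j$. Put $\delta_i=\tau(a_i)-a_i$. Since the $dz_j$ form a basis of $\Omega_A$, we have relations
\[ \delta_i=\textstyle\sum_jb_{ij}T_j+Q_i(\delta), \]
where $b_{ij}\in A$ and the polynomials $Q_i$ over $A$ have only terms of degree at least two. Choose $c>0$ so that all these coefficients have valuation at least $-c\mu$. Induction on $|\alpha|\geq1$ gives $\val\partial_\alpha a_i\geq-(2|\alpha|-1)c\mu$. So for each $f\in A$ there is a constant $C_f$ with
\begin{equation} \label{eq:cauchy}
\val\partial_\alpha f\geq-(C_f+2c|\alpha|)\mu\qquad\text{for all }\alpha.
\end{equation}

Fix an integer $C>2c$. For $x\in X_g^{\an}$ and $r\in[C\mu(x),\infty]$, define $x_r$ by
\[ \val f(x_r)=\min_\alpha\big(\val\partial_\alpha f(x)+|\alpha|r\big), \]
with $x_\infty=x$. By \eqref{eq:cauchy}, this is the Gauss valuation of a convergent power series, and it is continuous in $(x,r)$. For $r<\infty$ the point $x_r$ is generic, since a nonzero function has nonzero Taylor series at every point.

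The series $\delta_i$ have Gauss valuation at least $(C-c)\mu(x)$, while $\min_i\val a_i\leq0$. It follows that for every form $h$ over $K^\circ$,
\begin{equation} \label{eq:small}
\min\big(v(h)(x_r),(C-c)\mu(x)\big)=\min\big(v(h)(x),(C-c)\mu(x)\big).
\end{equation}
The homotopy is $(x,\theta)\mapsto x_{C\mu(x)/\theta}$ for $\theta\in[0,1]$. Since $\mu\to\infty$ at the boundary of $X_g^{\an}$, equation \eqref{eq:small} shows that it extends continuously by the identity. For large $C$, the same equation shows that it preserves the given PL functions.

Finally, for $f\neq0$ the $\partial_\alpha f$ generate the unit ideal. So $\val f(x_{C\mu(x)})$ is at most a constant times $\mu(x)$. By \eqref{eq:cauchy}, a fixed finite set of indices $\alpha$ then suffices to compute the minimum. This gives the definability statement.
\end{proof}

The end map of these homotopies will be definable, and we need it to be PL. For non-projective $X$ this takes some care, because a continuous semilinear function on an unbounded set need not be Lipschitz. That difficulty, and the role of Lipschitz extension, are explained in \cite[Section 3]{DHLY24}.

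\begin{lem} \label{lem:PL}
Suppose $X$ is normal. If $f\colon X^{\an}\to\RR$ is continuous and definable, then a positive integer multiple of $f$ is PL.
\end{lem}

\begin{proof}
\emph{Step 1: $f$ factors through truncated coordinates.} Write $f=F\circ v$. Since $v$ is proper onto its image, $F$ is continuous on $v(X^{\an})$. Consider the semilinear set of pairs $(a,a')$ in $v(X^{\an})^2$ with $\lambda(a)=\lambda(a')$ and $F(a)\neq F(a')$. On it, put
\[ \mu=\min\{\min(a_i,a_i')\mid a_i\neq a_i'\}. \]
Divide this set into cells on which $\lambda$, $\mu$ and $F(a)-F(a')$ are affine and $\{i\mid a_i\neq a'_i\}$ is constant.

If $\mu/\lambda$ were unbounded on a cell, that cell would contain a ray on which $\lambda$ is constant and $\mu\to\infty$. Along this ray $a$ and $a'$ have the same limit, which lies in $v(X^{\an})$ because $\lambda$ is proper. The affine function $F(a)-F(a')$ would then tend to zero, hence vanish on the ray, a contradiction.

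So $\mu<C\lambda$ for some $C$. Therefore $f=\Phi\circ\xi$, where $\xi=(\lambda,\xi_0,\dots,\xi_n)$ is the proper PL map of truncated coordinates. The function $\Phi$ is continuous and semilinear on the closed semilinear set $Z=\xi(X^{\an})$.

\emph{Step 2: bounded $f$.} Write $Z$ as a finite union of polyhedra on which $\Phi$ is affine. If $\Phi$ is bounded, then it is Lipschitz. For two polyhedra that meet, this follows from Hoffman's bound, and two disjoint polyhedra are a positive distance apart. For a large integer $L$, the formula $\inf_{a\in Z}(\Phi(a)+L|w-a|_\infty)$ therefore extends $\Phi$ to a continuous semilinear function on $\RR^{n+2}$. This extension is a minimum of maxima of affine functions, so a multiple of $f$ is PL.

\emph{Step 3: reduction to the bounded case.} Choose an arrangement $\cH$ such that $Z$ is a union of faces and $\Phi$ agrees with an affine function $\ell_\sigma$ on the closure of each face $\sigma\subseteq Z$. After scaling, all the $\ell_\sigma$ and all $\ell\in\cH$ have integer slopes. Write each of the PL functions $\ell_\sigma(\xi)$ and $\ell(\xi)$ as $v(V)-v(V')$, with $V$ and $V'$ of a common degree. Let $\pi\colon X'\to\ol X$ be the normalized blowup of the product of the ideals generated by $V_\partial$ and by all the sets $V$, $V'$ and $V\cup V'$. It is an isomorphism over $X$.

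Near each point of $X'^{\an}$, each $\ell_\sigma(\xi)$ differs by a bounded function from the valuation of a local equation of a Cartier divisor supported on $X'\setminus X$. Also, each $\ell(\xi)$ extends to a continuous map $X'^{\an}\to[-\infty,\infty]$.

Fix $x'\in X'^{\an}$, and let $\cH_0$ consist of those $\ell\in\cH$ whose extension vanishes at $x'$. On a small neighborhood $\Omega$ of $x'$, we have $|\ell(\xi)|\leq1$ for $\ell\in\cH_0$, and every other $\ell(\xi)$ has a constant nonzero sign. Let $\tau$ be the polyhedron on which $\cH_0$ vanishes and the other $\ell$ weakly have these signs. By Hoffman's bound, $\tau$ is nonempty and $\xi(\Omega\cap X^{\an})$ stays within a bounded distance of it. Every face $\sigma$ that meets $\xi(\Omega\cap X^{\an})$ contains $\tau$ in its closure, so the corresponding $\ell_\sigma$ agree on $\tau$. Hence $f-\val g_{x'}$ is bounded near $x'$, where $g_{x'}$ is a local equation of a Cartier divisor supported on $X'\setminus X$.

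Let $B$ be a prime divisor in $X'\setminus X$. Every nonempty open subset of $B^{\an}$ contains general $K$-points of $B$, so $\ord_B(g_{x'})$ is locally constant for $x'\in B^{\an}$. As $B^{\an}$ is connected, it is constant. The $g_{x'}$ are thus local equations of a single Cartier divisor $D$.

Let $A$ be the effective Cartier divisor cut out on $X'$ by the ideal we blew up. It has support $X'\setminus X$, and $-A$ is $\pi$-ample. For large $k$, the sheaf $\pi_*\cO(-kA-D)$ is an ideal on $\ol X$ which is trivial on $X$ and generates $\cO(-kA-D)$. Let $V$ and $V_A$ be sets of forms generating this ideal and the ideal we blew up. Then $f-v(V)+kv(V_A)$ is locally bounded on the compact space $X'^{\an}$, hence bounded. Steps 1 and 2 apply to it.
\end{proof}

\begin{prop} \label{prop:retract}
Let $X$ be smooth, let $\varphi_1,\dots,\varphi_m$ be PL functions, and let $\Sigma_0$ be a compact subset of a tropical skeleton $\Sigma(G)$. There are a skeleton $\Upsilon\supseteq\Sigma_0$ which is a strong deformation retract of $X^{\an}$, and a proper map $P$ from $X^{\an}$ to a Euclidean space, with the following properties. The components of $P$ are PL and include the $\varphi_i$, the map $P$ is injective on $\Upsilon$, and $P(\Upsilon)=P(X^{\an})$.
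\end{prop}

\begin{proof}
Choose a chart in which the $\varphi_i$ are monomial and the elements of $G$ are scalar multiples of characters. Apply Theorem \ref{thm:HL}. Its homotopy preserves $\lambda$ and the $\varphi_i$. It fixes $\Sigma(G)$ by Lemma \ref{lem:rigid}(2) and the remark following that lemma.

Pass to a finer chart as in Theorem \ref{thm:HL}(3). Lemma \ref{lem:truncate} gives a skeleton $\Upsilon\supseteq\Sigma_0$, with retraction $\theta$. Choose a truncation $\xi$ that is inactive on $\Upsilon$, and apply Lemma \ref{lem:inflate} to $\lambda$, the $\varphi_i$ and the $\xi_i$. The resulting homotopy fixes $\Upsilon$.

The image of $p$ consists of generic points, so $\rho_0\circ p$ takes values in $\Upsilon_0\cap U^{\an}$. Concatenating the three homotopies gives a strong deformation retraction of $X^{\an}$ onto $\Upsilon$. It preserves $\lambda$ and the $\varphi_i$, and its end map is $\rho=\theta\circ\rho_0\circ p$.

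The functions $v(x_i)\circ\rho$ are finite, continuous and definable. By Lemma \ref{lem:PL}, they become PL after multiplication by some integer $k>0$. Take
\[ P=(\varphi_1,\dots,\varphi_m,\ \lambda,\ k\,v\circ\rho). \]
This map is proper and injective on $\Upsilon$, and it satisfies $P\circ\rho=P$.
\end{proof}

\section{General members of linear systems} \label{sec:general}

We now turn a PL retraction into a tropicalization map. In this section $X$ may be singular.

\begin{thm} \label{thm:realize}
Let $\Upsilon\subseteq X^{\an}$ be a skeleton. Let $P=(\varphi_1,\dots,\varphi_m)\colon X^{\an}\to\RR^m$ be a proper map with PL components, which is injective on $\Upsilon$ and satisfies $P(\Upsilon)=P(X^{\an})$. Then there are a finite set $E$, an arrangement $\Pi$ in $\RR^m$, and a closed embedding of $X$ in an open toric subvariety $Y$ of a projective space, such that
\begin{equation} \label{eq:trop}
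\Trop(X)\cong\bigsqcup_\sigma\ \sigma\times\big\{t\in[0,\infty]^E\ \big|\ |\supp t|\leq d-\dim\sigma\big\}
\end{equation}
as a subspace of $\RR^m\times[0,\infty]^E$. Here $\sigma$ runs over the faces of $\Pi$ contained in $P(\Upsilon)$. The first component of $\trop$ is $P$, and each $\varphi_i$ is a difference of two minima of tropical coordinates. The map $\trop$ has a continuous section $s$ with $s(P(x),0)=x$ for all $x\in\Upsilon$.
\end{thm}

The proof occupies the rest of the section. Take a chart for $\Upsilon$ and refine it as in Lemma \ref{lem:reduced}. Refine it further so that the $\varphi_i$ are monomial. Clearing denominators, write
\[ \varphi_i=\val A_i-\val A_0, \]
where $A_0,\dots,A_m$ are sets of monomials of a common degree, none having a common zero on $X$.

By a cell we now mean a cell in the tropicalization of any torus orbit that meets $X$. We say that a set $V$ of monomials is \textbf{affine} on a cell if a single member attains $\val V$ on the whole cell. By concavity, a product $VV'$ is affine on a cell if and only if both factors are.

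\begin{lem} \label{lem:systems}
There are sets $V_0,\dots,V_m$ of monomials of a common degree, none having a common zero on $X$, with $\varphi_i=\val V_i-\val V_0$. There are also an arrangement $\Pi$ in $\RR^m$ and a partition of each $\Trop(X\cap O)$, for $O$ an orbit, into finitely many Gr\"obner cells. These satisfy:
\begin{enumerate}
\item Each $V_i$ is affine on each cell, and $P$ maps each cell affinely onto a face of $\Pi$.
\item The set $\trop(\Upsilon)$ is a union of cells. Over each face $\sigma\subseteq P(\Upsilon)$ it contains exactly one cell $\gamma_\sigma$, which maps bijectively to $\sigma$.
\item For each $i$ and $\sigma$, the members of $V_i$ that attain the minimum on $\gamma_\sigma$ define an immersion of $O_{\gamma_\sigma}$ in a projective space.
\item The set $V_0$ defines an immersion of $X$ in a projective space.
\end{enumerate}
\end{lem}

\begin{proof}
For a monomial PL function $\psi=\val V-\val V'$, put $[\psi]=V\cdot V'\cdot(V\cup V')$. If $[\psi]$ is affine on a cell, then $\psi$ is affine and of constant sign there.

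Choose an arrangement $\cH$ in $N_\RR$, with integer slopes, such that $\trop(\Upsilon)$ is a union of faces. Choose a truncation $\xi$ that is inactive on $\Upsilon$. For $\ell\in\cH$, the monomial PL function $\ell(\xi)$ agrees with $\ell$ near $\trop(\Upsilon)$. Set
\[ W_0=\{x_0,\dots,x_n\}\cdot A_0\cdots A_m\cdot\prod_{\ell\in\cH}[\ell(\xi)]. \]
Partition each $\Trop(X\cap O)$ into Gr\"obner cells on which $W_0$ is affine, in such a way that $\trop(\Upsilon)$ is a union of cells. Then $P$ is affine on each cell. Choose $\Pi$, with integer slopes, so that the image of each cell is a union of faces. Set
\[ W=W_0\cdot\prod_{\ell\in\Pi}[\ell(P)], \]
where $\ell(P)$ is written using products of the $A_i$ and scalars. Subdivide each cell by the preimages of the faces of $\Pi$. Then $W$ is affine on each new cell, each new cell maps onto a face, and (2) holds.

Let $w\in\gamma_\sigma$. The members of $W$ that are minimal at $w$ are minimal on all of $\gamma_\sigma$. We claim that the convex hull $F$ of their exponents has dimension $n-\dim\sigma$. Let $\tau\supseteq\gamma_\sigma$ be the affine subspace of $N_\RR$ on which these monomials have equal valuations. Then $W$ is affine on a small open cell $\tau_0$ of $\tau$ containing $w$. Every $\ell\in\cH$ has constant sign on $\tau_0$, so $\tau_0\subseteq\trop(\Upsilon)$. Likewise $P$ is affine on $\tau_0$ and maps it into $\sigma$. Since $P$ is injective on $\trop(\Upsilon)$, we get $\dim\tau\leq\dim\sigma$. This proves the claim.

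For each lattice point $\alpha$ of the Newton polytope of $A_iW^n$, choose $c_\alpha\in K$ of the least valuation such that $\val(c_\alpha x^\alpha)\geq\val(A_iW^n)$ on all of $\RR^{n+1}$. This is possible because $\Gamma$ is divisible. Let $V_i$ be the set of the monomials $c_\alpha x^\alpha$. Then $\val V_i=\val(A_iW^n)$, which gives (1) and the formula for $\varphi_i$. Part (4) holds because $\{x_0,\dots,x_n\}$ is a factor of $W$.

The exponents of the members of $V_i$ that are minimal on $\gamma_\sigma$ include all lattice points in a lattice translate of $nF$. Since $\dim F\leq n$, their differences generate all lattice vectors parallel to $F$. By the claim, these are all the characters that are constant on $\gamma_\sigma$. This gives (3).
\end{proof}

For $w\in P(\Upsilon)$, let $\upsilon(w)$ be the point of $\Upsilon$ over $w$. The map $\upsilon$ is continuous because $P$ is proper. We abbreviate $S_\sigma=S_{\gamma_\sigma}$ and $r_\sigma=r_{\gamma_\sigma}$.

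For $w\in\sigma$, the point $r_\sigma(\upsilon(w))$ is the generic point of a component of $S_\sigma$. Preimages of closed sets under $r_\sigma$ are open, so this component is locally constant in $w$, hence constant. Call it $C_\sigma$. It is generically reduced by Lemma \ref{lem:reduced}. So the set $C_\sigma^\circ$ of points of $C_\sigma$ at which $S_\sigma$ is smooth is open in $S_\sigma$ and dense in $C_\sigma$.

Choose $\nu>d$ with $\nu\geq|V_i|$ for all $i$, and put $E=\{0,\dots,m\}\times\{1,\dots,\nu\}$. For $e=(i,j)\in E$, let $h_e$ be a $K^\circ$-linear combination of the members of $V_i$, and set
\[ t_e=\val h_e-\val V_i\colon X^{\an}\to[0,\infty]. \]
Given a cell $\gamma$, divide $h_e$ by a member of $V_i$ that is minimal on $\gamma$. This gives a Laurent polynomial $u_e$ with $\val u_e=t_e$ over $\ol\gamma$, and a subscheme $H_e\subseteq O_\gamma$ as in Section \ref{sec:initial}. The $H_e$ move in base point free linear systems. For $\gamma=\gamma_\sigma$ they are hyperplane sections for an immersion, by Lemma \ref{lem:systems}(3).

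Choose the $h_e$ one at a time, each with general coefficients and general residues. By Bertini's theorems \cite[Th\'eor\`eme 6.3]{Jo83}, we can arrange the following for all $I\subseteq E$.
\begin{itemize}
\item[(G1)] For every cell $\gamma$, we have $\dim(S_\gamma\cap H_I)\leq d-\dim\gamma-|I|$. In particular, this intersection is empty if $|I|>d-\dim\gamma$.
\item[(G2)] If $|I|\leq d-\dim\sigma$, then $C_\sigma^\circ\cap H_I$ is nonempty, smooth, and dense in $C_\sigma\cap H_I$. If $|I|<d-\dim\sigma$, then it is irreducible.
\item[(G3)] The common zero locus on $X$ of the $h_e$ with $e\in I$ has dimension at most $d-|I|$. For each $i$, the $h_{ij}$ have the same span as $V_i$.
\end{itemize}

Let $x\in X^{\an}$ lie over a cell $\gamma$ with $P(\gamma)=\sigma$, and let $I=\supp t(x)$. Then $r_\gamma(x)\in S_\gamma\cap H_I$, so (G1) gives
\begin{equation} \label{eq:support}
|\supp t(x)|\leq d-\dim\gamma\leq d-\dim\sigma.
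\end{equation}
As $\nu>d$, it follows that $\min_jt_{ij}=0$ for every $i$. Hence
\[ \varphi_i=\min_j\val h_{ij}-\min_j\val h_{0j}. \]

Let $Y$ be the complement, in the projective space with coordinates indexed by $E$, of the $m+1$ coordinate subspaces $\{h_{i1}=\dots=h_{i\nu}=0\}$. The $h_e$ define an immersion $X\to Y$ by (G3) and Lemma \ref{lem:systems}(4). Its analytification is proper because $P$ is, so it is a closed embedding.

The formulas above identify $\Trop(Y)$ with $\RR^m\times\{t\mid\min_jt_{ij}=0\text{ for all }i\}$, and they identify $\trop$ with $(P,t)$. Let $Q$ be the right side of \eqref{eq:trop}. By \eqref{eq:support}, we have $\Trop(X)\subseteq Q$. The next lemma gives the reverse inclusion and completes the proof of Theorem \ref{thm:realize}.

\begin{lem} \label{lem:section}
There is a continuous map $s\colon Q\to X^{\an}$ such that $(P,t)\circ s$ is the identity and $s(w,0)=\upsilon(w)$.
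\end{lem}

\begin{proof}
Let $U'\subseteq U$ be the locus where no $h_e$ vanishes. Let $\Sigma'$ be the tropical skeleton of the group generated by $M$ and the $h_e/x_0^{\deg h_e}$. It is closed in $U'^{\an}$, and the map $(\trop,t)\colon U'^{\an}\to N_\RR\times[0,\infty)^E$ is proper.

For each $\sigma$ and each $I$ with $|I|\leq d-\dim\sigma$, choose a generic point $\eta_{\sigma,I}$ of $C_\sigma^\circ\cap H_I$. By (G2), there is a choice to make only when $|I|=d-\dim\sigma$. Let $w\in\sigma$, and let $t$ be finite with support $I$. By Lemma \ref{lem:wall}(2), there is a unique point of $\Sigma'$ which lies over $\trop\upsilon(w)$, has the given value of $t$, and reduces to $\eta_{\sigma,I}$. Call it $s(w,t)$. By uniqueness, $s(w,0)=\upsilon(w)$.

The set $Q$ is the union of the finitely many closed boxes
\[ B=\ol\sigma\times[0,\infty]^I,\qquad|I|=d-\dim\sigma. \]
Fix one of them, and put $B^\circ=\sigma\times(0,\infty)^I$.

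\emph{Step 1: $s$ is continuous on $\sigma\times[0,\infty)^I$.} Let $(w_k,t_k)\to(w,t)$ in this set. We may assume that all the $t_k$ have the same support $J$, which contains $J_0=\supp t$. By properness, it suffices to show that every cluster point $x$ of the sequence $s(w_k,t_k)$ equals $s(w,t)$.

We have $x\in\Sigma'$, so by Lemma \ref{lem:wall}(1), $r_\sigma(x)$ is the generic point of a component $C'$ of $S_\sigma\cap H_{J_0}$. The set $r_\sigma^{-1}(C')$ is open, so $\eta_{\sigma,J}\in C'$. If $J_0=J$, this gives $r_\sigma(x)=\eta_{\sigma,J}$. Otherwise $|J_0|<d-\dim\sigma$ and $C'$ meets $C_\sigma^\circ$, so $r_\sigma(x)=\eta_{\sigma,J_0}$ by (G2). In either case $x=s(w,t)$.

\emph{Step 2: $s|_{B^\circ}$ extends to a continuous map $s_B\colon B\to U^{\an}$.} Put $a=\dim\sigma$, and choose characters $\chi_1,\dots,\chi_a$ whose valuations are coordinates on $\gamma_\sigma$. Consider
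\[ q=(\chi_1,\dots,\chi_a,(u_e)_{e\in I})\colon U\to\GG_m^a\times\AA^I. \]
By Step 1 and Lemma \ref{lem:rigid}(1), $q$ maps $s(B^\circ)$ into the Gauss skeleton.

Fix $(w,t)\in B$. It has a basis of neighborhoods whose intersections with $B^\circ$ are convex. The images of these intersections under $s$ are connected, and they are relatively compact in $U^{\an}$ because $\trop$ is bounded on them. So the set of cluster points of $s|_{B^\circ}$ at $(w,t)$ is nonempty, compact and connected.

Let $J=\{e\mid t_e=\infty\}$. All these cluster points map under $q$ to the same Gauss point of the orbit $\GG_m^a\times\GG_m^{I\setminus J}$, which has dimension $d-|J|$. They lie on the common zero locus of the $h_e$ with $e\in J$, which has dimension at most $d-|J|$ by (G3). There are therefore finitely many of them, and by connectedness exactly one. This gives $s_B$.

\emph{Step 3: $s_B(w,t)=s(w,t)$ whenever $t$ is finite.} For $w\in\sigma$ this is Step 1. Otherwise $w$ lies in a face $\delta\subseteq\ol\sigma$ of smaller dimension. Then $J=\supp t$ satisfies $|J|<d-\dim\delta$.

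Consider the path $x_\theta=s_B(w,\theta t)$ for $\theta\in[0,1]$. It lies in $\Sigma'$, over the point $\trop\upsilon(w)$ of $\gamma_\delta$. By Step 1 and the continuity of $\upsilon$, we have $x_0=\upsilon(w)$. For $\theta>0$, the point $r_\delta(x_\theta)$ is a generic point of $S_\delta\cap H_J$. It is locally constant in $\theta$, hence constant on $(0,1]$. Since $r_\delta^{-1}(C_\delta)$ is open and contains $x_0$, this point lies in $C_\delta$. By (G2) it equals $\eta_{\delta,J}$. Thus $x_1=s(w,t)$.

The points with finite $t$ are dense in the intersection of any two boxes. So by Step 3 the maps $s_B$ agree on overlaps, and they glue to the required map.
\end{proof}

\section{Faithful tropicalizations} \label{sec:main}

\begin{thm} \label{thm:all}
Every quasi-projective variety over $K$ has a faithful tropicalization.
\end{thm}

\begin{proof}
We may assume $d\geq1$. Theorem \ref{thm:HL} and Lemma \ref{lem:truncate} give a skeleton onto which $U^{\an}$ maps preserving $\lambda$. Its image in $N_\RR$ therefore contains a $d$-dimensional polyhedron $\sigma$ on which $\lambda$ agrees with an affine function $\ell$, where $\ell$ is unbounded on $\sigma$ if $X$ is not projective. The part $\Upsilon$ lying over $\sigma$ is again a skeleton.

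A truncation that is inactive on $\Upsilon$ gives a PL map $X^{\an}\to N_\RR$ which agrees with $\trop$ on $\Upsilon$. Let $P_0$ be its composite with the nearest-point projection to $\sigma$, which is continuous and semilinear.

If $X$ is projective, put $P=P_0$. Otherwise, choose a rational recession direction $e$ of $\sigma$ along which $\ell$ has slope one, and put
\[ P=P_0+\max\big(0,\,\lambda-\ell\circ P_0\big)\,e. \]
Then $\ell\circ P\geq\lambda$, so $P$ is proper. In both cases $P$ takes values in $\sigma$ and agrees with $\trop$ on $\Upsilon$. A multiple of $P$ has PL components, and Theorem \ref{thm:realize} applies to it.
\end{proof}

\begin{thm} \label{thm:smooth}
Let $X$ be a smooth quasi-projective variety over $K$. Fix a morphism $X\to T_0$ to a torus, piecewise linear functions $\varphi_1,\dots,\varphi_m$ on $X^{\an}$, and a compact subset $\Sigma_0$ of a tropical skeleton. There are a smooth toric variety $Y$, a closed embedding $X\to Y\times T_0$ over $T_0$, and a continuous section $s\colon\Trop(X)\to X^{\an}$ of the tropicalization map such that:
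\begin{itemize}
\item $s\circ\trop$ is the end of a strong deformation retraction of $X^{\an}$ onto the image of $s$;
\item the image of $s$ contains $\Sigma_0$;
\item each $\varphi_i$ is an integral piecewise linear function of the tropical coordinates.
\end{itemize}
\end{thm}

\begin{proof}
We may assume $d\geq1$. Add the valuations of the coordinates of $T_0$ to the list of the $\varphi_i$. Proposition \ref{prop:retract} gives $\Upsilon$ and $P$, and Theorem \ref{thm:realize} gives a closed embedding $X\to Y$ with a section $s$. The tropicalization of $X$ in $Y\times T_0$ is the graph of a continuous function on its tropicalization in $Y$, so we may identify the two. The second and third assertions follow.

Let $A$ be the image of $s$. By \eqref{eq:trop}, $A$ deformation retracts onto $\Upsilon$, and so does $X^{\an}$. The inclusion $A\subseteq X^{\an}$ is therefore a homotopy equivalence.

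Apply Theorem \ref{thm:HL} again, to a chart which refines the one used in Section \ref{sec:general} and in which the functions $h_e/x_0^{\deg h_e}$ are scalar multiples of characters. The homotopy preserves $X^{\an}$, and it retracts $X^{\an}$ onto a subset $\Upsilon_1$. By Lemma \ref{lem:rigid}(2), it fixes each of the sets $s(B^\circ)$ from the proof of Lemma \ref{lem:section}. Their union is dense in $A$, so $A\subseteq\Upsilon_1$.

By Theorem \ref{thm:HL}(3) and Lemma \ref{lem:rigid}(3), applying $\exp(-v)$ for a suitable chart identifies $(\Upsilon_1,A)$ with a locally compact semialgebraic set and a closed semialgebraic subset. Such a pair is triangulable, so it has the homotopy extension property. The inclusion $A\subseteq\Upsilon_1$ is a homotopy equivalence, so $A$ is a strong deformation retract of $\Upsilon_1$, and hence of $X^{\an}$.

Let $H$ be such a deformation of $X^{\an}$, with end map $H_1$. Then $s\circ\trop\circ H$ is a homotopy relative to $A$ from $s\circ\trop$ to $H_1$. Following $H$ by the reverse of this homotopy proves the first assertion.
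\end{proof}

The theorem also gives faithfulness on $\Sigma_0$ in the sense of \cite{BPR16, GRW16}. Take the functions $f_j$ of \cite{DHLY24} for a tropical skeleton containing $\Sigma_0$. On the compact set $\Sigma_0$, each $\val f_j$ agrees with a PL function, by truncation, and we may include these among the $\varphi_i$. Then the valuation of every nonzero rational function is, on $\Sigma_0$, an integral piecewise linear function of the tropical coordinates. That is, $\trop$ is injective and unimodular on $\Sigma_0$.

\begin{cor} \label{cor:small}
Let $X$ be a smooth projective variety, and fix an open cover of $X^{\an}$. There is a closed embedding of $X$ in a projective space whose tropicalization is faithful, whose section is onto a strong deformation retract of $X^{\an}$, and for which every fiber of $\trop$ lies in a member of the cover.
\end{cor}

\begin{proof}
The PL functions $\min(v(g),C)$ separate the points of the compact space $X^{\an}$. So there are finitely many of them whose joint fibers refine the cover. Apply Theorem \ref{thm:smooth} to these, with $T_0$ trivial. The variety $Y$ is open in a projective space, in which $X$ is closed.
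\end{proof}

We end with a statement for arbitrary varieties: faithful tropicalizations are cofinal among the tropicalizations of very affine open subsets.

\begin{cor} \label{cor:open}
Let $X$ be any variety over $K$, and let $f_1,\dots,f_r$ be nonzero rational functions on $X$. There is a dense open subset $U\subseteq X$ with a closed embedding in a torus, having the $f_i$ among its coordinates, such that $U^{\an}\to\Trop(U)$ admits a continuous section.
\end{cor}

\begin{proof}
Choose a smooth dense affine open subset on which the $f_i$ are units, and apply Theorem \ref{thm:smooth} to the map $(f_1,\dots,f_r)$ to $\GG_m^r$. Let $U$ be the preimage of the dense torus of $Y\times\GG_m^r$. It is nonempty by (G3), and $s$ restricts to a section over $\Trop(U)$.
\end{proof}

\end{document}
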